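\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Paths}{\mathcal{P}}
\newcommand{\PMM}{\textup{\textsc{PMM}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\out}{out}

\title{Locality of Small-Depth Circuits and\\ the Parallel Complexity of Symmetry Breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

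\begin{abstract}
\noindent
We study the depth that circuits of polynomial size and unbounded fan-in need to colour a graph of bounded degree, or to find a maximal independent set or a maximal matching in it. This depth corresponds to time on a CRCW PRAM with polynomially many processors. It is known that a list can be $3$-coloured in time $O(\log\log^* n)$, and that this is optimal without concurrent writes (Fich and Ramachandran, SPAA~1990). With concurrent writes, to our knowledge, even constant time had not been excluded. We prove that all three problems have complexity $\Theta(\log\log^* n)$, where the lower bound holds already on a single path.

The proof resembles a method from logic-based learning (van Bergerem, LICS~2019): once a background structure is fixed, distant elements can be dropped, and the output becomes a function of spheres. This turns a circuit of depth $d$ into a distributed algorithm that takes $2^{O(d)}$ rounds on small graphs. As further consequences, a locally checkable problem on graphs of bounded degree is in $\mathrm{AC}^0$ if and only if it is solvable in a constant number of rounds, and every such problem has depth $O(\log\log^* n)$ or $\Omega(\log\log\log n)$. Both ends of this gap are attained.
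\end{abstract}

\section{Introduction}
\label{sec:intro}

In a \emph{labelling problem}, we are given a graph, and we have to label its vertices or edges so that certain constraints are met. The standard examples are proper colourings, maximal independent sets, and maximal matchings. Sequentially, they are found by a greedy algorithm. In parallel, the difficulty is that adjacent vertices may look alike and still need different labels. For this reason, they are called \emph{symmetry-breaking} problems.

We consider two classic models. In the \emph{LOCAL model} of distributed computing \cite{Lin92}, vertices have distinct identifiers, and after $r$ rounds every vertex has to choose its label from what it sees within distance about $r$. In the \emph{circuit model}, the whole graph is given to a circuit of polynomial size and unbounded fan-in, and we measure the depth. The latter model corresponds to the concurrent-read concurrent-write (CRCW) PRAM with polynomially many processors \cite{SV84}.

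\begin{exa}
\label{exa:list}
Consider a directed path with vertex set $\{1,\dots,n\}$. The names of the vertices form a proper colouring with $n$ colours. Following Cole and Vishkin \cite{CV86}, let every vertex replace its colour by the first bit position in which it differs from the colour of its successor, together with its own bit in this position. The colouring stays proper, and after $\log^* n+O(1)$ repetitions, at most eight colours remain. The final colour of a vertex depends only on the next $\log^* n+O(1)$ vertices. A circuit can collect them by repeated squaring, so depth $O(\log\log^* n)$ suffices.
\end{exa}

Linial \cite{Lin92} showed that $\Omega(\log^* n)$ rounds are necessary in the LOCAL model. His argument does not apply to circuits, since a single gate can read the entire input. Circuits can make real use of this. For example, if only polylogarithmically many vertices are non-isolated, then a circuit of constant depth can follow paths of any length (see \cite{AMSS12}), and it can even $2$-colour them. The problem we settle is whether such global computation can beat the algorithm from Example~\ref{exa:list}, and in particular whether symmetry can be broken in constant depth.

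Our approach has a parallel in van Bergerem's work on learning first-order logic with counting \cite{vB25}, which builds on \cite{GR17}. That logic also has access to global numerical information. The key idea in \cite{vB25} is that this information is constant once the background structure is fixed, and that parameters far from the examples can be discarded. What remains is a disjunction of sphere formulas, that is, a table indexed by local neighbourhoods. Our argument has a similar shape, with a small graph in the role of the examples and its distant parts in the role of the parameters. In \cite{vB25}, the idea is justified by a Hanf normal form and works on every background structure. Circuits have no such normal form, and as we have just seen, a background of isolated vertices does not work. Our main step is to construct one that does.

\subsection{Our Contributions}

In Section~\ref{sec:locality}, we prove a locality theorem for circuits. If a circuit of size $n^c$ and depth $d$ solves a labelling problem on structures with $n$ elements, then the problem can be solved in $2^{O(cd)}$ rounds on structures with $(\log n)^{1/3}$ elements, provided that $2^{O(cd)}$ is below $\log\log n$. The theorem uses no unproven assumption. The circuit may be non-uniform, and its output may depend on the names of the elements in any way.

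In Section~\ref{sec:symmetry}, we conclude that colouring a path with any constant number of colours requires depth $\Omega(\log\log^* n)$, and so does finding a maximal independent set or a maximal matching in it. The bound is tight on all graphs of bounded degree. It also holds for randomised CRCW PRAMs with polynomially many processors.

In Section~\ref{sec:lcl}, we turn to general problems on structures of bounded degree. A problem is solvable in constant depth if and only if solutions can be defined by disjunctions of sphere formulas with a linear order. A locally checkable problem has depth either $O(\log\log^* n)$ or $\Omega(\log\log\log n)$. For every sufficiently large degree bound, sinkless orientation has depth $\Theta(\log\log\log n)$.

\subsection{Related Work}

The method of \cite{CV86} was extended to graphs of bounded degree by Goldberg, Plotkin, and Shannon \cite{GPS88}, and time $O(\log\log^* n)$ for lists was achieved by Han \cite{Han89}. Fich and Ramachandran \cite{FR90} proved the matching lower bound for list colouring on PRAMs without concurrent writes. With concurrent writes, \cite{GPS88} gives bounds of $\Omega(\log n/\log\log n)$ for $2$-colouring and for maximal independent sets in graphs of unbounded degree. These rest on the hardness of parity and majority. We are not aware of an earlier super-constant bound in this model for $3$-colouring a list, or for maximal independent sets or maximal matchings in graphs of bounded degree.

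The work closest to our locality theorem is by Ghaffari, Kuhn, and Uitto \cite{GKU19}. They turn lower bounds of $T$ rounds in the LOCAL model into lower bounds of $\Omega(\log T)$ rounds for massively parallel computation, by solving a connectivity problem with any algorithm that is not local. We use this idea as well. Their results assume a conjecture on the hardness of connectivity. They also apply only to \emph{component-stable} algorithms, whose output on one component does not depend on the others, and this is a real restriction \cite{CDP21}. For circuits, we replace the conjecture by a theorem of Rossman \cite{Ros18,Ros24}, which improves on \cite{Ajt89,BIP98}, and we prove the stability that we need. The latter step follows Rossman's idea \cite{Ros08} of planting a small graph in a random one and using the low sensitivity of circuits. For local computation algorithms, a simulation by distributed algorithms was given in \cite{GHLMS16}.

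In finite model theory, Grohe and Schwentick \cite{GS00} proved that order-invariant first-order queries are local. Anderson, van Melkebeek, Schweikardt, and Segoufin \cite{AMSS12} showed that invariant queries computed in constant depth are local with a polylogarithmic radius. Our way of rewiring neighbourhoods layer by layer goes back to these two papers. For recent work on invariant logics over structures of bounded degree, see \cite{LTW25,GG26}. Such results do not apply to symmetry breaking, because no isomorphism-invariant query colours a cycle.

\section{Preliminaries}
\label{sec:prelim}

We write $[n]$ for $\{1,\dots,n\}$. Logarithms have base $2$, and $\log^* n$ is the number of times we have to apply the logarithm to $n$ to reach a value of at most $1$.

\subsection{Relational Structures}

Throughout, $\sigma$ is a finite signature of unary and binary relation symbols. All structures are finite, and $U(\A)$ is the universe of $\A$. Two distinct elements are \emph{adjacent} if they occur in a common tuple. Distance and degree refer to this adjacency relation. The \emph{$r$-neighbourhood} $\Nb_r^\A(v)$ is the substructure induced by the elements at distance at most $r$ from $v$. The \emph{$r$-sphere} of $v$ is this neighbourhood with $v$ as a distinguished element. A \emph{sphere formula} is a first-order formula stating that a sphere has a given isomorphism type.

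A class $\K$ of $\sigma$-structures is \emph{admissible} if it is closed under isomorphisms, induced substructures, and disjoint unions, and if it contains the one-element structure with empty relations. Examples are the graphs of degree at most $\Delta$, the forests of degree at most $\Delta$, and the class $\Paths$ of disjoint unions of directed paths. We let $\K[m]$ be the set of structures in $\K$ whose universe is a subset of $[m]$.

\subsection{Labelling Problems}

Fix $q\ge 1$. A \emph{labelling} of $\A$ assigns a value $\lambda(v,w)\in\{0,1\}^q$ to every pair with $\dist(v,w)\le 1$. We think of $\lambda(v,v)$ as the label of $v$.

\begin{defi}
\label{def:problem}
A \emph{labelling problem} $\Pi$ on an admissible class $\K$ specifies a set of labellings for every $\A\in\K$, called the \emph{solutions}, such that
\begin{enumerate}
\item isomorphisms map solutions to solutions, and
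\item every solution of a disjoint union $\A\uplus\B$ restricts to a solution of $\A$.
\end{enumerate}
It is \emph{locally checkable} with radius $\rho$ if there is a set of isomorphism types of labelled $\rho$-spheres such that a labelling is a solution exactly if the labelled $\rho$-sphere of every element has a type in this set.
\end{defi}

Locally checkable problems were introduced by Naor and Stockmeyer \cite{NS95}. All concrete problems in this paper are locally checkable.

\begin{defi}
A \emph{rule on $[m]$} is a function $\Lambda$ that assigns a value in $\{0,1\}^q$ to every triple $(\G,v,w)$ with $\G\in\K[m]$ and $v,w\in U(\G)$. It \emph{solves $\Pi$ with radius $r$} if, for every $\F\in\K[m]$, the labelling
\[ (v,w)\mapsto\Lambda\bigl(\Nb_r^\F(v),v,w\bigr) \]
is a solution of $\F$. We let $r_\Pi(m)$ be the least $r\ge1$ for which such a rule exists, and $r_\Pi(m)=\infty$ if there is none.
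\end{defi}

The function $r_\Pi$ is non-decreasing. A rule of radius $r$ is a deterministic LOCAL algorithm with $r+1$ rounds for structures with identifiers from $[m]$. Hence, lower bounds in the LOCAL model are lower bounds for $r_\Pi$.

\subsection{Circuits and Complexity Measures}

Circuits consist of NOT gates and of AND and OR gates of unbounded fan-in. The \emph{size} is the number of gates, including the inputs, and the \emph{depth} is the length of a longest path. A structure with universe $[n]$ is presented by one input bit for every possible tuple of every relation. The circuit has $q$ output bits for every pair in $[n]^2$. It \emph{solves $\Pi$ on $n$ elements} if, for every $\A\in\K$ with universe $[n]$, the outputs at the pairs of distance at most $1$ form a solution. When we speak of the depth of a problem, we refer to circuit families of polynomial size. The class $\mathrm{AC}^0$ consists of the problems of constant depth.

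For bounded degree, this encoding and the encoding by pointers can be converted into each other in constant depth. A CRCW PRAM with polynomially many processors and time $t\le n$, with the instruction set of \cite{SV84}, is simulated by circuits of polynomial size and depth $O(t)$ \cite{SV84}.

\begin{rem}
\label{rem:random}
Randomness does not help for locally checkable problems on structures of bounded degree, by Adleman's argument \cite{Adl78}. Suppose that a randomised circuit succeeds on every admitted input with probability at least $1/2$. There are at most $2^{|\sigma|n^2}$ inputs, so there are $|\sigma|n^2+1$ random strings such that every input is solved with one of them. We run the circuit with all these strings, check the results, and output the first correct one. This keeps the size polynomial and adds only a constant to the depth.
\end{rem}

We use two results from circuit complexity. For $z\in\{0,1\}^M$, let $z^{\oplus j}$ be $z$ with the bit $z_j$ flipped.

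\begin{thm}[Boppana \cite{Bop97}]
\label{thm:boppana}
There is a constant $b$ such that every function $f\colon\{0,1\}^M\to\{0,1\}$ computed by a circuit of size at most $S\ge2$ and depth at most $d$ satisfies
\[ \sum_j \Pr_z\bigl[f(z)\ne f(z^{\oplus j})\bigr]\le (b\log S)^d , \]
where $z$ is uniformly distributed.
\end{thm}

The second result concerns iterated permutation matrix multiplication.

\begin{framed}
\noindent $\PMM(M,k)$
\begin{description}
\item[Input] permutations $\pi_1,\dots,\pi_k$ of $\{0,\dots,M-1\}$, given as Boolean matrices
\item[Task] Decide whether $\pi_k\circ\dots\circ\pi_1$ fixes $0$.
\end{description}
\end{framed}

\begin{thm}[Rossman \cite{Ros18}, see {\cite[Theorem~1.1]{Ros24}}]
\label{thm:rossman}
There are constants $\gamma>0$ and $k_0$ such that the following holds for all sufficiently large $M$ and all $k$ with $k_0\le k\le\log\log M$. Every formula of unbounded fan-in and depth at most $\sqrt{\log M}$ that solves $\PMM(M,k)$ has at least $M^{\gamma\log k}$ leaves.
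\end{thm}

The cited statement even allows depth $\log M/(\log\log M)^{O(1)}$.

\section{Locality of Small-Depth Circuits}
\label{sec:locality}

The main result of this section turns circuits into rules. It needs no bound on the degree.

\begin{thm}
\label{thm:locality}
There is a constant $K$ such that, for all $\sigma$ and $q$, there is an $n_0$ with the following property. Let $n\ge n_0$ and $c,d\ge1$ be integers, let
\[ r:=2^{Kcd}\quad\text{and}\quad m:=\bigl\lfloor(\log n)^{1/3}\bigr\rfloor, \]
and assume that $r\le\frac12\log\log n$. If a labelling problem $\Pi$ is solved on $n$ elements by a circuit of size at most $n^c$ and depth at most $d$, then $r_\Pi(m)\le r$.
\end{thm}

We will mostly use it in the following form.

\begin{cor}
\label{cor:lifting}
For $n\ge n_0$, every circuit of size at most $n^c$ that solves $\Pi$ on $n$ elements has depth at least
\[ \frac{1}{Kc}\,\log\min\Bigl\{r_\Pi\bigl(\lfloor(\log n)^{1/3}\rfloor\bigr),\ \tfrac12\log\log n\Bigr\}. \]
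\end{cor}

The idea of the proof is as follows. We place a small structure $\F$ next to a random background, which contains many copies of $\F$ and of the neighbourhood $\Nb_r^\F(v)$. The output at $v$ hardly notices whether the distant part of \emph{another} copy is present, because there are many such copies and the circuit has low sensitivity. Suppose that it does notice the distant part of its \emph{own} copy. Then the circuit can tell which distant part is connected to $v$, and we can use it to multiply permutations. This contradicts Theorem~\ref{thm:rossman}.

We choose $K$ to be an integer with $K>1+84/\gamma$ and $2^K>k_0$. For the rest of the section, fix $n,c,d,r,m$ and $\Pi$ as in Theorem~\ref{thm:locality}, let $\K$ be the underlying class, and let $C$ be the circuit. Set
\[ M:=\lfloor\sqrt n\rfloor\quad\text{and}\quad k:=r-1 . \]
The bound on $r$ gives $c,d\le\log\log\log n$. Therefore, all estimates that we claim for large $n$ hold from some $n_0$ on that depends only on $\sigma$ and $q$. In particular, $k_0\le k\le\log\log M$.

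\subsection{The Background Structure}

Let $P$ be the set of pairs $(\F,v)$ with $\F\in\K[m]$ and $v\in U(\F)$. Since $m^2\le(\log n)^{2/3}$, we have
\[ |P|\le m\cdot2^{m+|\sigma|m^2}=n^{o(1)}. \]
We use a \emph{test slot} $0$ and \emph{background slots} $(p,j)$ for $p\in P$ and $j\in[M-1]$. There are $n^{1/2+o(1)}$ slots. Hence, we can fix a set $W$ of size $n$ that contains all pairs $(s,u)$, where $s$ is a slot and $u\in[m]$.

Putting a structure from $\K[m]$ into every slot defines a structure with universe $W$. In it, slot $s$ carries a copy of its structure via $u\mapsto(s,u)$, and there are no other tuples. This structure belongs to $\K$, because $\K$ is admissible.

Now we make the following independent random choices.
\begin{enumerate}
\item Into every background slot $((\F,v),j)$, we put either $\F$ or $\Nb_r^\F(v)$, according to a fair coin.
\item We choose a bijection $\iota\colon W\to[n]$ uniformly at random.
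\end{enumerate}
Let $\G\in\K[m]$ and $v,w\in U(\G)$. We put $\G$ into the test slot, move the resulting structure to $[n]$ via $\iota$, and run $C$ on it. The output at the pair $(\iota(0,v),\iota(0,w))$ is denoted by $\out(\G,v,w)$.

\subsection{Dropping Distant Elements}

Fix $p=(\F,v)\in P$, an element $w$ with $\dist^\F(v,w)\le1$, and one of the $q$ output bits. Let $\Hh:=\Nb_r^\F(v)$. We want to show that $\out(\F,v,w)$ and $\out(\Hh,v,w)$ rarely differ in this bit.

We abbreviate the slots $0,(p,1),\dots,(p,M-1)$ by $0,1,\dots,M-1$. Let $\omega$ consist of $\iota$ and the coins of all other slots. For $z=(z_0,\dots,z_{M-1})\in\{0,1\}^M$, let $\B(z)$ be the structure on $W$ in which slot $j$ holds $\F$ if $z_j=1$ and $\Hh$ if $z_j=0$. The other slots are filled according to $\omega$. Let $f_\omega(z)$ be the chosen output bit of $C$ at $(\iota(0,v),\iota(0,w))$ on input $\iota(\B(z))$. For uniformly distributed $z$, set
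\[ \eta_j:=\Pr_{\omega,z}\bigl[f_\omega(z)\ne f_\omega(z^{\oplus j})\bigr]. \]
Then $\eta_0$ is the probability that we want to bound. We first treat the other slots.

\begin{lem}
\label{lem:stable}
For all $j\ge1$, it holds that $\eta_j\le M^{-3/4}$.
\end{lem}

\begin{proof}
Let $j,j'\ge1$. The permutation of $W$ that exchanges the slots $j$ and $j'$ fixes the test slot. It maps $\B(z)$ to $\B(z')$, where $z'$ is $z$ with the bits $j$ and $j'$ exchanged. Composing $\iota$ with this permutation does not change its distribution, so $\eta_j=\eta_{j'}$.

Now fix $\omega$. Since $\Hh$ is a substructure of $\F$, every input bit of $C$ in $\iota(\B(z))$ is either a constant or one of the bits of $z$. Thus, $f_\omega$ is computed by a circuit of size at most $n^c$ and depth at most $d$. We apply Theorem~\ref{thm:boppana} and average over $\omega$. This yields $(M-1)\eta_j\le(bc\log n)^d=n^{o(1)}$, and the claim follows for large $n$.
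\end{proof}

The next lemma uses $C$ to test products of permutations.

\begin{lem}
\label{lem:test}
There is a distribution over circuits $T$ with the following properties. Each $T$ takes an instance $\bar\pi=(\pi_1,\dots,\pi_k)$ of $\PMM(M,k)$ as input, has depth at most $d+3$, and has at most $2n^c+5$ gates besides its inputs. For every $\bar\pi$, with $g:=\pi_k\circ\dots\circ\pi_1$, it holds that
\[ \Pr\bigl[T(\bar\pi)=1\bigr]=\eta_{g^{-1}(0)} . \]
\end{lem}

\begin{proof}
We assign levels to the elements $u\in[m]$ by
\[ \lev(u):=\min\bigl\{\max\{\dist^\F(v,u)-1,\,0\},\ k\bigr\}, \]
where the distance is $\infty$ if $u\notin U(\F)$. The elements $v$ and $w$ have level $0$, and the levels of adjacent elements differ by at most $1$. A tuple of $\F$ that is missing in $\Hh$ has an entry at distance more than $r$ from $v$. All its entries then have distance at least $r=k+1$, so they all have level $k$.

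We obtain a structure $\B^{\bar\pi}(z)$ from $\B(z)$ by rewiring the tuples between consecutive levels in the slots $0,\dots,M-1$. Whenever such a tuple has entries $(j,u)$ and $(j,u')$, in either order, with $\lev(u)=i-1$ and $\lev(u')=i$, we replace the entry $(j,u')$ by $(\pi_i(j),u')$.

Let $g_0$ be the identity, let $g_i:=\pi_i\circ g_{i-1}$, and define a permutation $\theta$ of $W$ by
\[ \theta(j,u):=\bigl(g_{\lev(u)}(j),\,u\bigr) \]
on the slots $0,\dots,M-1$ and by the identity elsewhere. It fixes $(0,v)$ and $(0,w)$. Let $z\circ g$ be the vector whose $j$th bit is $z_{g(j)}$. We claim that $\theta$ is an isomorphism from $\B(z\circ g)$ to $\B^{\bar\pi}(z)$. There are three kinds of tuples of $\F$ to check.
\begin{itemize}
\item A tuple inside a level $i<k$ is present in every slot of both structures, and $\theta$ permutes its copies.
\item A tuple between the levels $i-1$ and $i$ is present in every slot of $\B(z\circ g)$. Its copy in slot $j$ is mapped to the tuple with entries $(g_{i-1}(j),u)$ and $(\pi_i(g_{i-1}(j)),u')$. As $j$ varies, these are exactly the rewired copies.
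\item A tuple inside level $k$ is present in slot $j$ of $\B(z\circ g)$ if and only if it belongs to $\Hh$ or $z_{g(j)}=1$. This is also the condition for it to be present in slot $g(j)$ of $\B^{\bar\pi}(z)$.
\end{itemize}
This proves the claim.

To sample $T$, we choose $\omega$ and $z$ at random and hard-wire them. The circuit $T$ runs $C$ on $\iota(\B^{\bar\pi}(z))$ and on $\iota(\B^{\bar\pi}(z^{\oplus0}))$. It accepts if the chosen output bits at $(\iota(0,v),\iota(0,w))$ differ. Every input bit of the two copies of $C$ is a constant or an entry of one of the $k$ matrices. The comparison takes five gates and depth $3$.

Fix $\bar\pi$, and let $\omega'$ be $\omega$ with $\iota$ replaced by $\iota\circ\theta$. By the claim, $\iota(\B^{\bar\pi}(z))=(\iota\circ\theta)(\B(z\circ g))$. Moreover, $z^{\oplus0}\circ g=(z\circ g)^{\oplus g^{-1}(0)}$. Since $\theta$ fixes $(0,v)$ and $(0,w)$, the circuit $T$ accepts if and only if
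\[ f_{\omega'}(z\circ g)\ne f_{\omega'}\bigl((z\circ g)^{\oplus g^{-1}(0)}\bigr). \]
The pair $(\omega',z\circ g)$ has the same distribution as $(\omega,z)$, so this happens with probability $\eta_{g^{-1}(0)}$.
\end{proof}

The following lemma is our substitute for the Hanf normal form.

\begin{lem}
\label{lem:drop}
It holds that $\eta_0<M^{-1/4}$.
\end{lem}

\begin{proof}
Assume that $\eta_0\ge M^{-1/4}$. By Lemmas~\ref{lem:stable} and~\ref{lem:test}, the random circuit $T$ accepts every yes-instance of $\PMM(M,k)$ with probability at least $M^{-1/4}$ and every no-instance with probability at most $M^{-3/4}$. We amplify this gap in three steps, as in \cite{AB84}. Each step combines independent samples of the circuit from the previous step. For large $n$, the error probabilities are bounded as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
step & error on a yes-instance & error on a no-instance\\\hline
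OR of $\lceil\sqrt M\rceil$ samples & $e^{-M^{1/4}}$ & $2M^{-1/4}\le1/2$\\
AND of $M^2$ samples & $M^2e^{-M^{1/4}}\le1/2$ & $2^{-M^2}$\\
OR of $M^2$ samples & $2^{-M^2}$ & $M^2\,2^{-M^2}$
\end{tabular}
\end{center}
There are at most $2^{kM\log M}$ instances. By the union bound, some outcome of the random choices gives a circuit that solves $\PMM(M,k)$ on all of them.

This circuit has size at most $n^{c+3}$ and depth at most $d+6\le\sqrt{\log M}$. Unfolding it and pushing the negations to the inputs yields a formula of no larger depth with at most
\[ n^{(c+3)(d+6)}\le n^{28cd} \]
leaves. On the other hand, we have $M\ge n^{1/3}$ and $\log k\ge Kcd-1\ge(K-1)cd>84cd/\gamma$. So Theorem~\ref{thm:rossman} requires at least $M^{\gamma\log k}>n^{28cd}$ leaves, which is a contradiction.
\end{proof}

It remains to find one background that works for all small structures.

\begin{proof}[Proof of Theorem~\ref{thm:locality}]
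There are at most $|P|\cdot m\cdot q=n^{o(1)}$ choices of $(\F,v)$, $w$, and the output bit. By Lemma~\ref{lem:drop} and the union bound, we can fix the coins and $\iota$ such that
\begin{equation}
\label{eq:local}
\out(\F,v,w)=\out\bigl(\Nb_r^\F(v),v,w\bigr)
\end{equation}
for all $\F\in\K[m]$ and all $v,w\in U(\F)$ with $\dist^\F(v,w)\le1$. With these choices fixed, $\out$ is a rule on $[m]$.

Let $\F\in\K[m]$. With $\F$ in the test slot, the input of $C$ belongs to $\K$, so $C$ outputs a solution. This input is the disjoint union of a copy of $\F$ and another structure from $\K$. By Definition~\ref{def:problem}, the labelling $(v,w)\mapsto\out(\F,v,w)$ is a solution of $\F$. By \eqref{eq:local}, the rule $\out$ solves $\Pi$ with radius $r$.
\end{proof}

\section{Symmetry Breaking on Graphs of Bounded Degree}
\label{sec:symmetry}

We now determine the depth of the classic symmetry-breaking problems.

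\begin{thm}
\label{thm:symmetry}
Let $\chi\ge3$ and $\Delta\ge2$.
\begin{enumerate}
\item Every polynomial-size circuit family that properly $\chi$-colours all directed paths with vertex set $[n]$ has depth $\Omega(\log\log^* n)$. The same holds for finding a maximal independent set or a maximal matching, and for cycles in place of paths.
\item On graphs of degree at most $\Delta$, a $(\Delta+1)$-colouring, a maximal independent set, and a maximal matching can be found in polynomial size and depth $O(\log\log^* n)$.
\end{enumerate}
\end{thm}

Together with Remark~\ref{rem:random} and the simulation from \cite{SV84}, this gives the lower bound for PRAMs.

\begin{cor}
A CRCW PRAM with polynomially many processors needs time $\Omega(\log\log^* n)$ to colour a doubly linked list of $n$ elements with a constant number of colours, or to find a maximal independent set or a maximal matching in it. This also holds for randomised algorithms that succeed with probability at least $1/2$.
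\end{cor}

For the first part of the theorem, we need Linial's lower bound \cite{Lin92}. We include the short proof from \cite{LS14} to confirm that it applies to rules on $\Paths$.

\begin{lem}
\label{lem:linial}
If $\Pi$ is the $\chi$-colouring problem on $\Paths$, then $r_\Pi(m)\ge\frac12(\log^* m-\log^*\chi)$.
\end{lem}

\begin{proof}
Call a function $A$ on the increasing $\ell$-tuples over $[m]$ \emph{proper} if $A(x_1,\dots,x_\ell)\ne A(x_2,\dots,x_{\ell+1})$ whenever $x_1<\dots<x_{\ell+1}$. A rule of radius $r$ gives a proper function for $\ell=2r+1$ with at most $\chi$ values: take the colour of the middle vertex of the path $x_1\to\dots\to x_\ell$.

If $A$ is proper with at most $t$ values and $\ell\ge2$, then
\[ A'(x_1,\dots,x_{\ell-1}):=\{A(x_1,\dots,x_{\ell-1},y)\mid x_{\ell-1}<y\le m\} \]
has at most $2^t$ values. It is proper, because $A(x_1,\dots,x_\ell)$ belongs to $A'(x_1,\dots,x_{\ell-1})$ but not to $A'(x_2,\dots,x_\ell)$. After $2r$ such steps, we reach an injective function on $[m]$. Hence, $\log^* m\le2r+\log^*\chi$.
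\end{proof}

The second part combines the methods of \cite{CV86,GPS88,Han89}, and we give the details for completeness.

\begin{proof}[Proof of Theorem~\ref{thm:symmetry}]
\emph{Lower bound.} We have $\log^*\lfloor(\log n)^{1/3}\rfloor=\log^* n-O(1)$. By Corollary~\ref{cor:lifting} and Lemma~\ref{lem:linial}, $\chi$-colouring on $\Paths$ requires depth $\Omega(\log\log^* n)$.

We reduce this problem to colouring a single path with $2n$ vertices, using an Euler tour. Let $\A\in\Paths$ have universe $[n]$, and let $s_1<\dots<s_t$ be its vertices without a predecessor. Add a copy $a'$ of every vertex $a$, and use the edges
\begin{itemize}
\item $a\to b$ and $b'\to a'$ for every edge $a\to b$ of $\A$,
\item $a\to a'$ for every vertex $a$ without a successor, and
\item $s_i'\to s_{i+1}$ for all $i<t$.
\end{itemize}
The result is a single path from $s_1$ to $s_t'$ that contains $\A$. It can be computed in polynomial size and constant depth, and every proper colouring of it restricts to a proper colouring of $\A$. To obtain an odd number of vertices, we prepend one more vertex. To obtain a cycle, we join the last vertex to the first.

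Finally, on a directed path or cycle, the other two problems yield a $3$-colouring in constant depth. Given a maximal independent set, use one colour for its members, one for their successors, and one for the remaining vertices. Given a maximal matching, use one colour for the tails of its edges, one for their heads, and one for the unmatched vertices.

\emph{Upper bound.} For $i\in[\Delta]$, let $p_i(v)$ be the $i$th smallest neighbour of $v$, and let $p_i(v):=v$ if there is none. For each $p=p_i$, we compute a colouring with eight colours in which $v$ and $p(v)$ differ whenever $v\ne p(v)$.

We start with the names of the vertices as colours and repeat the step from Example~\ref{exa:list} with $p$ as the successor function. If $p(v)=v$, we use the first bit position. A step preserves the required property and shortens colours of $\ell$ bits to $\lceil\log\ell\rceil+1$ bits. The first step takes constant depth and leaves $O(\log\log n)$ bits. After $t=\log^* n+O(1)$ further steps, three bits remain.

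The final colour of $v$ is a fixed function of the colours that $v,p(v),\dots,p^t(v)$ have after the first step. We compute $p^2,\dots,p^t$ by repeated squaring in depth $O(\log t)$. For large $n$, the function has at most $\log n$ input bits, so a table evaluates it in polynomial size and constant depth.

The product of these $\Delta$ colourings is a proper colouring with $8^\Delta$ colours. Going through its colour classes greedily, we obtain a $(\Delta+1)$-colouring and a maximal independent set in constant additional depth. For a maximal matching, classify every edge by the colours of its two endpoints and by its positions in their sorted neighbour lists. Each of the constantly many classes is a matching, and we go through them greedily as well.
\end{proof}

\section{Locally Checkable Problems}
\label{sec:lcl}

In this section, $\K$ is an admissible class of degree at most $\Delta$, where $\Delta\ge2$.

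\subsection{Constant Depth}

For a structure with a linear order, an \emph{ordered sphere formula} $\varphi(x,y)$ describes the isomorphism type of the $r$-sphere of $x$ together with the induced order and a marked element $y$ at distance at most $1$. Distances are measured without the order. The next theorem shows that constant-depth circuits are no more powerful than hypotheses of the form used in \cite{vB25}, once these are given an order. It does not need local checkability.

\begin{thm}
\label{thm:ac0}
For a labelling problem $\Pi$ on $\K$, the following are equivalent.
\begin{enumerate}
\item $\Pi$ is in $\mathrm{AC}^0$.
\item The function $r_\Pi$ is bounded.
\item There are $q$ finite disjunctions of ordered sphere formulas that define the bits of a solution for every $\A\in\K$ and every linear order on $U(\A)$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication from (1) to (2) follows from Theorem~\ref{thm:locality}, since $r_\Pi$ is non-decreasing. The implication from (3) to (1) holds because first-order formulas can be evaluated in polynomial size and constant depth.

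From (2) to (3), we use the Ramsey argument of Naor and Stockmeyer \cite{NS95}. Let $r$ be a value that $r_\Pi$ takes for all large $m$, and let $\nu$ bound the size of the $r$-neighbourhoods in $\K$. A \emph{table} assigns a value in $\{0,1\}^q$ to each of the finitely many isomorphism types of ordered $r$-spheres with a marked element.

Fix $s$, let $m$ be sufficiently large, and let $\Lambda$ be a rule on $[m]$ that solves $\Pi$ with radius $r$. Every $\nu$-element set $X\subseteq[m]$ defines a table: place a given type on an initial segment of $X$, preserving the order, and apply $\Lambda$. By Ramsey's theorem, there is a set $Y\subseteq[m]$ of size $s+\nu$ all of whose $\nu$-element subsets define the same table.

Place an ordered structure from $\K$ with at most $s$ elements on an initial segment of $Y$. Each of its $r$-neighbourhoods is an initial segment of a $\nu$-element subset of $Y$. So the common table agrees with $\Lambda$ on this structure, and it defines a solution.

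Since there are only finitely many tables, one of them works for infinitely many $s$, and hence for all structures in $\K$. For each output bit, we take the disjunction of the ordered sphere formulas of those types on which the table sets this bit.
\end{proof}

\subsection{A Gap in the Depth}

Combining Theorem~\ref{thm:locality} with the speed-up argument of Chang, Kopelowitz, and Pettie \cite{CKP19} gives a gap for circuits.

\begin{thm}
\label{thm:gap}
Every locally checkable problem $\Pi$ on $\K$ either is solvable in depth $O(\log\log^* n)$ or requires depth $\Omega(\log\log\log n)$.
\end{thm}

\begin{proof}
Let $\rho$ be the checking radius. If $\Delta^{2(r_\Pi(m)+\rho)+1}>m$ for all $m$, then $r_\Pi(m)=\Omega(\log m)$, and Corollary~\ref{cor:lifting} gives the lower bound.

Otherwise, fix $m$ and a rule $\Lambda$ on $[m]$ that solves $\Pi$ with a radius $r$ such that $\Delta^{2R+1}\le m$ for $R:=r+\rho$. Given $\A\in\K$, join all pairs of distinct elements at distance at most $2R$. The resulting graph has degree less than $m$. By Theorem~\ref{thm:symmetry}, we can colour it with colours from $[m]$ in depth $O(\log\log^* n)$. We then apply $\Lambda$ to every $r$-neighbourhood, using the colours as names. This takes constant depth.

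To see that the result is a solution, consider an element $v$. The colouring is injective on $\Nb_R^\A(v)$, so it maps this neighbourhood to a structure $\F\in\K[m]$. Every element at distance at most $\rho$ from $v$ has the same $r$-neighbourhood in $\A$ as in $\Nb_R^\A(v)$. Hence, the labelled $\rho$-sphere of $v$ is isomorphic to a labelled $\rho$-sphere in the solution that $\Lambda$ produces on $\F$, so it has an allowed type.
\end{proof}

\subsection{Sinkless Orientation}

By Theorem~\ref{thm:symmetry}, the lower end of the gap is attained. For the upper end, we consider \emph{sinkless orientation}: orient the edges of a graph of degree at most $\Delta$ such that every vertex of degree $\Delta$ has an outgoing edge.

\begin{thm}
\label{thm:sinkless}
For every $\Delta\ge3$, sinkless orientation requires depth $\Omega(\log\log\log n)$. For every sufficiently large constant $\Delta$, it is solvable in depth $O(\log\log\log n)$.
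\end{thm}

The upper bound is a circuit implementation of the approach of Ghaffari and Su \cite{GS17}, which uses the shattering technique of Beck \cite{Bec91}.

\begin{proof}
For every fixed $\Delta\ge3$, deterministic LOCAL algorithms for sinkless orientation need $\Omega(\log s)$ rounds on $\Delta$-regular graphs with $s$ vertices and identifiers of $O(\log s)$ bits \cite{BFH16,CKP19}. Thus, $r_\Pi(m)=\Omega(\log m)$, and the lower bound follows from Corollary~\ref{cor:lifting}.

For the upper bound, by Remark~\ref{rem:random}, it suffices to give a randomised circuit that succeeds with probability at least $1/2$. Let $G$ be the input graph.

\emph{First phase.} Independently, leave every edge unoriented with probability $1/2$, and give it each of the two directions with probability $1/4$. Let $X$ be the set of vertices of degree $\Delta$ that have no outgoing edge or fewer than three unoriented edges. Erase the orientation of all edges incident with $X$. Let $Y$ be the set of vertices of degree $\Delta$ that now have no outgoing edge. Every vertex of $Y$ has at least three unoriented edges, and it lies in $X$ or has a neighbour in $X$. This phase takes constant depth.

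A vertex lies in $X$ with probability at most $p:=(3/4)^\Delta+\Delta^2 2^{-\Delta}$. Let $\Delta$ be so large that $4\Delta^8(\Delta+1)p\le1/2$, and let $t:=\lceil\log n\rceil+1$. We claim that, with probability at least $1/2$, all components of $G[Y]$ have fewer than $\Delta^4t$ vertices.

In a component with at least $\Delta^4t$ vertices, choose a maximal set of vertices with pairwise distance at least $4$ in $G$. This set has at least $t$ elements, and it is connected in the graph that joins vertices at distance at most $7$. So it has a $t$-element subset that is connected in this graph. The graph has degree less than $\Delta^8$, and hence it has at most $n(4\Delta^8)^t$ connected sets of size $t$. For vertices with pairwise distance at least $4$, the events of being in $X$ or adjacent to $X$ depend on disjoint sets of edges. Each has probability at most $(\Delta+1)p$. The union bound gives a total of at most $n2^{-t}\le1/2$, which proves the claim.

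\emph{Second phase.} Assume that the components are small, and let $G'$ consist of $Y$ and the unoriented edges inside $Y$. Let $L:=\lceil\log(\Delta^4t)\rceil$, and call a cycle of $G'$ \emph{short} if its length is at most $2L+1$. Let $Z$ be the set of vertices of $Y$ that lie on a short cycle or have an unoriented edge leaving $Y$. Vertices of $Y\setminus Z$ have degree at least $3$ in $G'$. Every vertex of $Y$ has distance at most $L$ from $Z$ in $G'$, since otherwise its $L$-neighbourhood would be a tree with more than $2^L$ vertices.

A walk in $G'$ is specified by its first vertex and by a sequence of positions in sorted neighbour lists. There are $n\cdot(\log n)^{O(1)}$ specifications of walks of length at most $2L+1$, and we order them in a fixed way. We complete the orientation as follows.
\begin{enumerate}
\item Unoriented edges leaving $Y$ are oriented away from $Y$.
\item Among the walks that go once around a short cycle, an edge on a short cycle follows the first one that contains it.
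\item Every other edge of $G'$ is oriented towards its endpoint closer to $Z$. Ties and all remaining edges are decided by the names of the endpoints.
\end{enumerate}
If a vertex lies on a short cycle, then the first walk through it in step~2 leaves it by an edge that no earlier walk contains. So this edge is outgoing. The other vertices of $Z$ get an outgoing edge in step~1, and those of $Y\setminus Z$ get one in step~3. Vertices of degree $\Delta$ outside $Y$ keep theirs from the first phase.

The last vertex of every specified walk is computed by composing its two halves recursively. This takes polynomial size and depth $O(\log L)=O(\log\log\log n)$. Given these values, $Z$, the distances to $Z$, and the three steps are computed in constant depth.
\end{proof}

\section{Conclusion}

We have shown that, on a suitable background structure, a circuit of polynomial size and depth $d$ labels small structures by looking only at spheres of radius $2^{O(d)}$. Lower bounds from distributed computing therefore transfer to circuits and to CRCW PRAMs. This determines the depth of colouring, maximal independent sets, and maximal matchings on graphs of bounded degree to be $\Theta(\log\log^* n)$. It also yields a characterisation of constant depth and a gap between $\log\log^* n$ and $\log\log\log n$ for locally checkable problems.

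Our method gives no bound beyond $\Omega(\log\log\log n)$. By Theorem~\ref{thm:sinkless}, this is the best possible bound that follows from $r_\Pi(m)=\Omega(\log m)$, but problems with a larger radius may well be harder. We have also not classified the depths strictly between constant and $\log\log^* n$. Finally, Theorem~\ref{thm:boppana} fails for circuits with parity gates, and it would be interesting to know whether such circuits can $3$-colour a list in constant depth.

\end{document}
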